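\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\id}{\mathrm{id}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{The regularization process in free probability theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In one variable, free convolution removes singularities unless large atoms prevent it. We prove theorems of this kind for any number $n$ of non-commuting variables. If a tuple $X$ has non-microstates free entropy dimension $n$, and $Y$ is any tuple free from $X$ with invertible covariance, then $X+Y$ has a dual system and bounded conjugate variables. In particular its free Fisher information is finite, although that of both summands may be infinite. For an arbitrary tuple, we show that along the free convolution semigroup maximal free entropy dimension, finite free entropy, finite free Fisher information and bounded conjugate variables all appear at one and the same time. We identify this time and bound it sharply. The proofs use the Wick polynomials attached to the half-shuffle equation between moments and free cumulants.
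\end{abstract}

\maketitle

\noindent Keywords: free cumulants, free convolution, Wick polynomials, free Fisher information, dual systems.

\section{Introduction}
\label{sect:intro}

Speicher's free cumulants \cite{Speicher} are the coordinates in which Voiculescu's free convolution becomes addition. Ebrahimi-Fard and Patras \cite{EP1,EP2} recast the passage from cumulants to moments as a linear half-shuffle equation $\Phi=e+\kappa\prec\Phi$ on a Hopf algebra of words, and lifted it to non-crossing partitions. Free convolution and its semigroups then correspond to the operations $\kappa+\kappa'$ and $t\kappa$ on infinitesimal characters. This description is formal, and leaves aside a striking analytic property of free convolution: it destroys singularities. The purpose of this article is to derive that property from the same equation, for any number of variables.

For one variable the phenomenon is well understood. Bercovici and Voiculescu \cite{BV} determined the atoms of $\mu\boxplus\nu$. Belinschi \cite{Bel} proved that, for compactly supported measures, $\mu\boxplus\nu$ has a bounded density whenever $\mu(\{x\})+\nu(\{y\})<1$ for all $x,y$. Belinschi and Bercovici \cite{BB} treated the powers $\mu^{\boxplus t}$.

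Non-commuting variables have no joint density. Their regularity is measured by Voiculescu's conjugate variables and free Fisher information \cite{V5}. The free Stam inequality \cite{V5} and the monotonicity theorem of Shlyakhtenko and Tao \cite{ST} show that finite Fisher information is preserved by free sums and by convolution powers. They give no information if it is infinite to begin with. Belinschi, Bercovici and Liu \cite{BBL} and Arizmendi, C\'ebron, Speicher and Yin \cite{ACSY} have described the atoms of linear pencils and of rational functions in free variables, but absence of atoms is much weaker than finite Fisher information.

We prove two results. The first, Theorem \ref{thm:sum}, concerns free $n$-tuples $X$ and $Y$. If $X$ has free entropy dimension $\delta^\star(X)=n$ and $1,Y_1,\ldots,Y_n$ are linearly independent, then $X+Y$ has a dual system and bounded conjugate variables. The hypothesis on $X$ is purely qualitative. It holds, for instance, when $X_1,\ldots,X_n$ are free and have arbitrary atomless laws. The tuple $Y$ may consist of matrices, or generate any finitely generated tracial von Neumann algebra.

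The second, Theorem \ref{thm:power}, describes the semigroup $X^{\boxplus t}$ of an arbitrary tuple. There is a critical time $t_c(X)$ such that $X^{\boxplus t}$ has a dual system and bounded conjugate variables for $t>t_c$, whereas
$$
\delta^\star(X^{\boxplus t})\le n-\tfrac14(1-t/t_c)^2\qquad\text{for } 1\le t<t_c .
$$
So the usual regularity conditions, which differ for general tuples, coincide along the semigroup at all times but at most one. We have $t_c=1/(1-\theta)$ for an invariant $\theta(X)$ that reduces to the mass of the largest atom when $n=1$. For centered orthonormal tuples we obtain the sharp bound $t_c\le 1+\|\sum_jX_j^2\|$. Two questions are left open: what happens at $t=t_c$, and the exact condition on two different singular summands, which is known for $n=1$.

The tools have a history. The Wick polynomials are Anshelevich's free Appell polynomials \cite{Ansh}, whose Hopf-algebraic meaning was found in \cite{EPTZ}. The expansion of the resolvent of a free sum into alternating words goes back to Haagerup \cite{Haag} and Lehner \cite{Leh}, and is closely related to Voiculescu's coalgebraic form of subordination \cite{Vco}. The commutator identity behind Lemma \ref{lem:letters} also underlies the free Stein kernels of C\'ebron, Fathi and Mai \cite{CFM}. The new step is to evaluate these series on the operators that delete the last letter of a word. Subordination then becomes a pair of equations between Hermitian forms, and a comparison with semicircular noise at a single scale bounds the deletion operators.

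Section \ref{sect:reg} recalls the notions of regularity. Section \ref{sect:wick} sets up the calculus of Wick series. Section \ref{sect:sum} contains the theorem on free sums, and the last section follows a tuple along its convolution semigroup.

\medskip

Throughout, $(\M,\tau)$ is a von Neumann algebra with a faithful normal tracial state, enlarged by free products when needed. A \emph{tuple} is an $n$-tuple of self-adjoint elements of $\M$. It is \emph{nondegenerate} if $1,X_1,\ldots,X_n$ are linearly independent, that is, if its covariance matrix is invertible. The letter $s$ denotes a standard semicircular tuple, free from the other variables.

\section{Regularity in one versus several variables}
\label{sect:reg}

Let $\partial_k$ be the derivation from $\Cb\langle x\rangle=\Cb\langle x_1,\ldots,x_n\rangle$ to its tensor square with $\partial_kx_j=\delta_{jk}1\otimes1$. When a tuple $X$ is fixed, we also write $\tau(P)$ for $\tau(P(X))$. The \emph{conjugate variables} of $X$, if they exist, are the elements $\xi_k\in L^2(W^*(X))$ such that
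$$
\tau(\xi_kP(X))=(\tau\otimes\tau)(\partial_kP)\qquad\text{for all }P\in\Cb\langle x\rangle .
$$
The free Fisher information is $\Phi^*(X)=\sum_k\|\xi_k\|_2^2$, and is infinite if they do not exist. For $n=1$ it is a constant times the integral of the cube of the density.

For $\varepsilon>0$, let $E_\varepsilon$ be the trace-preserving conditional expectation onto $W^*(X+\varepsilon s)$. The conjugate variables of $X+\varepsilon s$ are the $\varepsilon^{-1}E_\varepsilon(s_k)$, see \cite{V5}. We put
\begin{equation}
\label{iota}
\iota_X(\varepsilon)^2:=\sum_k\|E_\varepsilon(s_k)\|_2^2=\varepsilon^2\,\Phi^*(X+\varepsilon s).
\end{equation}
The non-microstates free entropy \cite{V5} and the free entropy dimension of Connes and Shlyakhtenko \cite{CS} are
\begin{align*}
\chi^*(X)&=\frac12\int_0^\infty\Big(\frac n{1+u}-\Phi^*(X+\sqrt u\,s)\Big)du+\frac n2\log 2\pi e,\\
\delta^\star(X)&=n-\liminf_{\varepsilon\to0}\iota_X(\varepsilon)^2 .
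\end{align*}
The number $\delta^\star$ dominates the dimensions $\delta^*$ and $\delta_0$ by \cite{CS,BCG}. In particular $\delta^\star(X)=n$ when the $X_j$ are free and atomless, since then $\delta_0(X)=n$ \cite{V23}. A tuple with $\delta^\star(X)=n$ is nondegenerate. Indeed, if $\sum c_jX_j$ is a scalar for a real unit vector $c$, then $\sum c_js_j\in W^*(X+\varepsilon s)$, and so $\iota_X(\varepsilon)\geq1$.

\begin{defn}
A tuple $X$ is \emph{regular}, with constant $\lambda$, if
$$
\big\|\big((\id\otimes\tau)\partial_kP\big)(X)\big\|_2\le\lambda\|P(X)\|_2
\qquad\text{for all }k\text{ and all }P\in\Cb\langle x\rangle .
$$
\end{defn}

This property is unaffected by invertible real affine changes of variables. Recall that a \emph{dual system} \cite{V5} is a family of bounded operators $D_k$ on $L^2(W^*(X))$ such that $[D_k,X_j]$ is $\delta_{jk}$ times the projection onto the constants.

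\begin{lem}
\label{lem:dual}
A regular tuple has a dual system. Its conjugate variables exist, lie in $W^*(X)$, and satisfy $\|\xi_k\|\le2\lambda$.
\end{lem}

The argument is standard. The map $(\id\otimes\tau)\partial_k$ defines a bounded operator $D_k$, and the Leibniz rule gives $[D_k,X_j]P=\delta_{jk}\tau(P)1$. The functional $(\tau\otimes\tau)\partial_kP=\tau(D_kP)$ is bounded on $L^2$, so $\xi_k$ exists. Since $(\tau\otimes\id)\partial_kP=(D_kP^*)^*$, the Leibniz rule also gives
$$
|\tau(\xi_kPQ)|=\big|\tau\big((D_kP^*)^*Q\big)+\tau(P\,D_kQ)\big|\le2\lambda\|P\|_2\|Q\|_2 .
$$
Hence $\xi_k$ is bounded, which proves the lemma.

\smallskip

We have $\Phi^*(X+\sqrt u\,s)\le\min(\Phi^*(X),n/u)$ by \cite{V5}. Together with the definitions, this yields the implications
\begin{equation}
\label{chain}
X\text{ regular}\ \Longrightarrow\ \Phi^*(X)<\infty\ \Longrightarrow\ \chi^*(X)>-\infty\ \Longrightarrow\ \delta^\star(X)=n .
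\end{equation}
Already for $n=1$ none of them can be reversed. For example, every singular continuous law has $\delta^\star=1$ and $\Phi^*=\infty$. We shall see that free convolution leads from the last condition back to the first.

\section{Wick series}
\label{sect:wick}

Let $z_1,\ldots,z_n$ be non-commuting indeterminates that commute with all coefficients. For a word $w=w_1\cdots w_m$ in the letters $1,\ldots,n$, put $|w|=m$ and $z_w=z_{w_1}\cdots z_{w_m}$. Write $X\cdot z=\sum_jX_jz_j$. The series of free cumulants and of moments of $X$ are
$$
R_X=\sum_{w\ne\emptyset}\kappa_{|w|}(X_{w_1},\ldots,X_{w_{|w|}})\,z_w,
\qquad
\Psi=\tau\big((1-X\cdot z)^{-1}\big).
$$
The half-shuffle equation \cite{EP1,EP2}, which sorts non-crossing partitions by their first block, reads
\begin{equation}
\label{half}
\Psi=1+R_X(z_1\Psi,\ldots,z_n\Psi).
\end{equation}

\begin{defn}
The \emph{Wick polynomials} $A_w\in\Cb\langle x\rangle$ of $X$ and its \emph{Wick series} $J_X$ are defined by
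$$
\sum_wA_wz_w=(1-x\cdot z+R_X)^{-1},\qquad J_X=\sum_wA_w(X)z_w .
$$
We write $J_X^\circ=J_X-1$.
\end{defn}

The polynomial $A_w$ is $x_w$ plus terms of lower degree, so the $A_w$ form a basis. For a centered tuple, $A_j=x_j$ and $A_{jk}=x_jx_k-\tau(X_jX_k)$. For $s$ we have $R_s=\sum z_j^2$, and the resulting recursion shows that $A_w(s)$ maps the vacuum of the full Fock space to the basis vector indexed by $w$. Thus
\begin{equation}
\label{semi}
J_{\varepsilon s}=\sum_w\varepsilon^{|w|}A_w(s)z_w,\qquad\text{with the }A_w(s)\text{ orthonormal in }L^2(\M).
\end{equation}

The following facts are known, see \cite{Ansh,Haag,Leh}.

\begin{prop}
\label{prop:wick}
\emph{(i)} We have $\tau(J_X)=1$, that is, $\tau(A_w)=0$ for $w\neq\emptyset$.

\emph{(ii)} The polynomial $(\id\otimes\tau)\partial_kA_w$ equals $A_v$ if $w=vk$, and is zero if $w$ does not end with $k$.

\emph{(iii)} If $Z$ is the sum of free tuples $X^{(1)},\ldots,X^{(N)}$ with Wick series $J_1,\ldots,J_N$, then
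$$
J_Z^\circ=\sum_{r\ge1}\ \sum_{i_1\ne i_2,\ldots,i_{r-1}\ne i_r}J_{i_1}^\circ\cdots J_{i_r}^\circ .
$$
\end{prop}

We include the short proof. By (\ref{half}), substituting $z_j\Psi$ for $z_j$ turns $1-X\cdot z+R_X$ into $(1-X\cdot z)\Psi$. Therefore
$$
(1-X\cdot z)^{-1}=\Psi\,J_X(z_1\Psi,\ldots,z_n\Psi).
$$
Applying $\tau$ gives (i), since the substitution is invertible. Differentiating the inverse that defines the $A_w$ gives $\partial_kA_w=\sum_{w=ukv}A_u\otimes A_v$, and (ii) follows from (i). For (iii), let $U_i$ be the sum of the alternating products with $i_1=i$, and let $W=1+\sum U_i$. Then $U_i=J_i^\circ(W-U_i)$, so $J_i^{-1}W=W-U_i$. Additivity of cumulants gives $J_Z^{-1}=\sum J_i^{-1}-(N-1)$, whence $J_Z^{-1}W=1$.

\smallskip

For $e\in W^*(X)$ define the scalar series $\wh e=\tau(J_Xe)$. Its constant term is $\tau(e)$, and $\wh 1=1$. If $X$ is centered and nondegenerate, let $X^1,\ldots,X^n$ be the basis of the real span of the $X_j$ with $\tau(X^kX_j)=\delta_{kj}$. Put $e_{kj}=X^kX_j-\delta_{kj}$, and let
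$$
\mathcal E_X=\{X_j,\ X^k,\ e_{kj},\ e_{kj}^*\ :\ 1\le j,k\le n\}.
$$
This is a finite set of centered polynomials in $X$ of degree at most two.

\begin{lem}
\label{lem:letters}
For a centered nondegenerate tuple,
\begin{align}
J_Xz_k&=\wh{X^k}+\sum_jJ_XX_j\,z_j\,\wh{X^k}-\sum_jJ_X\,z_j\,\wh{e_{kj}},\label{right}\\
z_k&=\wh{X^k}+\sum_j\wh{X^k}\,z_j\,\wh{X_j}-\sum_j\wh{e_{kj}^*}\,z_j.\label{left}
\end{align}
\end{lem}

To see this, write $J=J_X$. The resolvent identity, for series with coefficients in $\M\otimes\M$, is
$$
J\otimes1-1\otimes J=\sum_j(J\otimes1)\,(X_j\otimes1-1\otimes X_j)\,z_j\,(1\otimes J).
$$
By traciality, $\tau(X_jJX^k)=\delta_{jk}+\wh{e_{kj}}$ and $\tau(X^kJX_j)=\delta_{jk}+\wh{e_{kj}^*}$. Applying $\id\otimes\tau(\,\cdot\,X^k)$ to the resolvent identity gives (\ref{right}), and applying $\tau(X^k\,\cdot\,)\otimes\tau$ gives (\ref{left}).

\smallskip

We now evaluate series on operators. Call an $n$-tuple $a$ of operators on a finite-dimensional space $V$ \emph{nilpotent} if $a_w=a_{w_1}\cdots a_{w_m}$ vanishes for all long words. A series $g=\sum g_wz_w$ with coefficients in $\M$ then acts on $V\otimes L^2(\M)$ as $\sum a_w\otimes g_w$, and products of series act as products. When $a$ is understood and $f\in V$, we write $gf=\sum a_wf\otimes g_w$.

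By a \emph{form} on $V$ we mean a positive semidefinite Hermitian form, viewed as a quadratic function $H(f)$. It extends to $V\otimes L^2(\M)$ by $H(\sum f_i\otimes h_i)=\sum H(f_i)$ for orthonormal $h_i$. For $F\in V\otimes L^2(\M)$ and $\zeta\in L^2(\M)$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{CS}
H\big((\id\otimes\tau(\,\cdot\,\zeta))F\big)\le\|\zeta\|_2^2\,H(F).
\end{equation}

\begin{defn}
Given a nilpotent tuple $a$, the \emph{variance map} of $X$ sends a form $H$ to the form $\Lambda_X(H)(f)=H(J_X^\circ f)$.
\end{defn}

This map is linear and order preserving. Long compositions of variance maps vanish, since $a$ is nilpotent. As the coefficients of $J_X^\circ$ are centered, $H(J_Xf)=(H+\Lambda_X(H))(f)$.

\begin{lem}
\label{lem:split}
In the situation of Proposition \ref{prop:wick} (iii), with $\Lambda_i=\Lambda_{X^{(i)}}$,
$$
\Lambda_Z=\sum_{r\ge1}\ \sum_{i_1\ne i_2,\ldots,i_{r-1}\ne i_r}\Lambda_{i_r}\circ\cdots\circ\Lambda_{i_1}.
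$$
\end{lem}

Indeed, by freeness, alternating products of centered elements with different patterns $(i_1,\ldots,i_r)$ are orthogonal. For a fixed pattern, multiplication is isometric on the Hilbert tensor product of the centered subspaces. Hence $H(J_{i_1}^\circ\cdots J_{i_r}^\circ f)=\Lambda_{i_1}(H)(J_{i_2}^\circ\cdots J_{i_r}^\circ f)$, and we iterate.

\smallskip

The main example is the following. Let $V_m$ be the vector space whose basis consists of the words of length at most $m$. Let $S_k$ send a word $vk$ to $v$, and send to zero the words that do not end with $k$. The tuple $S$ is nilpotent, and a scalar series without constant term maps $V_m$ into $V_{m-1}$. For $f=\sum f_ww$ put $\Pi(f)=|f_\emptyset|^2$.

Given a tuple $Z$ with Wick polynomials $A_w$, put $f(Z)=\sum f_wA_w(Z)$. The coefficient of the empty word in $S_wf$ is $f_w$, so
\begin{equation}
\label{gram}
G:=\Pi+\Lambda_Z(\Pi)\qquad\text{satisfies}\qquad G(f)=\|f(Z)\|_2^2 .
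\end{equation}
By Proposition \ref{prop:wick} (ii), \emph{$Z$ is regular with constant $\lambda$ if and only if $G(S_kf)\le\lambda^2G(f)$ for all $k$, all $m$ and all $f\in V_m$.}

\section{The dual system of a free sum}
\label{sect:sum}

\begin{thm}
\label{thm:sum}
Let $X$ and $Y$ be free tuples. If $\delta^\star(X)=n$ and $Y$ is nondegenerate, then $X+Y$ is regular.

More precisely, let $X$ and $Y$ be free and nondegenerate. There are constants $\eta,C>0$ such that $X+Y$ is regular with constant
$$
C\big(1+\Phi^*(X+\varepsilon s)^{1/2}\big)
$$
for every $\varepsilon>0$ with $\varepsilon+\iota_X(\varepsilon)\le\eta$. They depend only on $n$, on an upper bound for the norms of the $X_j$ and $Y_j$, and on a positive lower bound for the two covariance matrices.
\end{thm}

The first assertion follows from the second, whose proof occupies most of this section. We may assume that $X$ and $Y$ are centered. The letter $C$ denotes constants with the stated dependence. All series are evaluated at $S$.

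Let $Z=X+Y$. By Lemma \ref{lem:split}, $\Lambda_Z(\Pi)$ is the sum of all alternating compositions of $\Lambda_X$ and $\Lambda_Y$ applied to $\Pi$. Let $H_X$ be $\Pi$ plus the terms in which $\Lambda_X$ is applied last, and define $H_Y$ symmetrically. These forms are compatible with the inclusions $V_m\subset V_{m+1}$, and
\begin{equation}
\label{subord}
\begin{gathered}
H_X=\Pi+\Lambda_X(H_Y),\qquad H_Y=\Pi+\Lambda_Y(H_X),\\
G=H_Y+\Lambda_X(H_Y)=H_X+\Lambda_Y(H_X).
\end{gathered}
\end{equation}
Write $|\cdot|_X$, $|\cdot|_Y$ and $|\cdot|$ for the square roots of $H_X$, $H_Y$ and $G$. From (\ref{subord}) we get
\begin{equation}
\label{norms}
\max(|f|_X,|f|_Y)\le|f|\le|f|_X+|f|_Y,\qquad |f|=|J_Xf|_Y=|J_Yf|_X .
\end{equation}
For centered $e\in W^*(X)$ and centered $b\in W^*(Y)$, put $\wh e=\tau(J_Xe)$ and $\wh b=\tau(J_Yb)$. By (\ref{CS}) and (\ref{subord}),
\begin{equation}
\label{letter}
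|\wh ef|_Y\le\|e\|_2\,|f|_X,\qquad|\wh bf|_X\le\|b\|_2\,|f|_Y .
\end{equation}

The two seminorms $|\cdot|_X$ and $|\cdot|_Y$ need not be comparable, so we must control $S$ between any two of them. Let $\lambda_m$ and $\mu_m$ be the least constants in $[0,\infty]$ such that, for all $f\in V_m$ and all $k$,
\begin{align*}
|S_kf|&\le\lambda_m\min(|f|_X,|f|_Y),\\
|S_k\wh ef|_Y&\le\mu_m|f|_X\qquad\text{for all }e\in\mathcal E_X\cup\{1\}.
\end{align*}
We have $\lambda_0=0$, and we shall bound $\lambda_m$ uniformly in $m$. The first lemma uses only nondegeneracy.

\begin{lem}
\label{lem:reduce}
For $m\geq1$ we have $\lambda_m\le C(1+\lambda_{m-1})$ and $\lambda_m\le C(1+\mu_m)$. In particular $\lambda_m$ and $\mu_m$ are finite.
\end{lem}

Apply (\ref{right}) to $f\in V_m$ and take the seminorm $|\cdot|_Y$ on $V_m\otimes L^2(\M)$. By (\ref{norms}), the left-hand side gives $|S_kf|$. Right multiplication by $X_j$ on $L^2(\M)$ has norm $\|X_j\|$. So (\ref{norms}) and (\ref{letter}) give the first of the two inequalities below, and the second is symmetric:
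\begin{align}
|S_kf|&\le C|f|_X+C\sum_j\sum_{e\in\mathcal E_X}|S_j\wh ef|,\label{1X}\\
|S_kf|&\le C|f|_Y+C\sum_j\sum_{b\in\mathcal E_Y}|S_j\wh bf|.\label{1Y}
\end{align}
Here $\wh ef$ and $\wh bf$ lie in $V_{m-1}$. With (\ref{letter}), this proves $\lambda_m\le C(1+\lambda_{m-1})$. Thus $\lambda_m$ is finite, and so is $\mu_m$, by (\ref{letter}) again.

Next take $e\in\mathcal E_X$ and put $g=\wh ef$, so that $|g|_Y\le C|f|_X$ and $|S_jg|_Y\le\mu_m|f|_X$. Apply (\ref{left}), written for $Y$, to $g$. Each term on its right-hand side begins with a factor $\wh b$ with $b\in\mathcal E_Y$. Hence (\ref{letter}) gives
$$
|S_kg|_X\le C|g|_Y+C\sum_j|S_j\wh{Y_j}g|_Y+C\sum_j|S_jg|_Y .
$$
The case $e=1$ of the definition of $\mu_m$ bounds the middle terms:
$$
|S_j\wh{Y_j}g|_Y\le\mu_m|\wh{Y_j}g|_X\le C\mu_m|g|_Y .
$$
Therefore $|S_k\wh ef|\le|S_kg|_X+|S_kg|_Y\le C(1+\mu_m)|f|_X$. Inserting this in (\ref{1X}) gives $|S_kf|\le C(1+\mu_m)|f|_X$ on $V_m$. Applying this last bound to $\wh bf$ in (\ref{1Y}), and using (\ref{letter}), gives $|S_kf|\le C(1+\mu_m)|f|_Y$. The lemma is proved.

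\smallskip

The second lemma brings in the noise.

\begin{lem}
\label{lem:noise}
If $0<\varepsilon\le1$ and $\varepsilon\lambda_m\le(3n)^{-1/2}$, then $\varepsilon\mu_m\le C(\varepsilon+\iota_X(\varepsilon))$.
\end{lem}

Let $H$ and $H'$ each be one of $H_X$, $H_Y$. On $V_m$ we have $H(S_wf)\le\lambda_m^{2|w|}H'(f)$ for $w\ne\emptyset$. By (\ref{semi}),
\begin{equation}
\label{halfbound}
\Lambda_{\varepsilon s}(H)\le\sum_{r\geq1}(n\varepsilon^2\lambda_m^2)^rH'\le\tfrac12H' .
\end{equation}
Expand $\Lambda_{X+\varepsilon s}(H_Y)$ by Lemma \ref{lem:split}. We know that $\Lambda_X(H_Y)\le H_X$. In (\ref{halfbound}) we are free to choose $H'=H_Y$ when a factor $\Lambda_X$ is to be applied next, and $H'=H_X$ at the last step. So an alternating composition containing $r$ factors $\Lambda_{\varepsilon s}$ sends $H_Y$ to a form bounded by $2^{-r}H_X$. There is one such composition with $r=0$, and there are four for each $r\geq1$. Hence
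\begin{equation}
\label{five}
\Lambda_{X+\varepsilon s}(H_Y)\le5H_X\qquad\text{on }V_m .
\end{equation}

Let $e\in\mathcal E_X\cup\{1\}$. Pair the expansion of $J_{X+\varepsilon s}^\circ$ in Proposition \ref{prop:wick} (iii) with $es_k$. By freeness, only the product $J_{\varepsilon s}^\circ J_X^\circ$ contributes if $e$ is centered, and only $J_{\varepsilon s}^\circ$ if $e=1$. In both cases
\begin{equation}
\label{extract}
\varepsilon z_k\wh e=\tau(J_{X+\varepsilon s}^\circ\,es_k)=\tau\big(J_{X+\varepsilon s}^\circ\,E_\varepsilon(es_k)\big).
\end{equation}
The second equality holds because the coefficients of the series lie in $W^*(X+\varepsilon s)$. Write $e=p(X)$ with $\deg p\le2$. Then $\|p(X)-p(X+\varepsilon s)\|\le C\varepsilon$, and so
$$
\|E_\varepsilon(es_k)\|_2\le\|p(X+\varepsilon s)E_\varepsilon(s_k)\|_2+C\varepsilon\le C(\iota_X(\varepsilon)+\varepsilon).
$$
Apply (\ref{extract}) to $f\in V_m$. By (\ref{CS}) and (\ref{five}), $\varepsilon|S_k\wh ef|_Y\le C(\varepsilon+\iota_X(\varepsilon))|f|_X$, as claimed.

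\smallskip

We can now finish the proof of Theorem \ref{thm:sum}. Put $c=(3n)^{-1/2}$ and $\rho=\varepsilon+\iota_X(\varepsilon)$. The two lemmas provide $C_0\geq1$ such that, for $\varepsilon\le1$,
$$
\lambda_m\le C_0(1+\lambda_{m-1}),\qquad\text{and}\qquad\varepsilon\lambda_m\le c\ \Longrightarrow\ \varepsilon\lambda_m\le C_0\rho .
$$
Let $\eta=c/(2C_0^2)$ and suppose that $\rho\le\eta$. If $\varepsilon\lambda_{m-1}\le C_0\rho$, then
$$
\varepsilon\lambda_m\le C_0\varepsilon+C_0^2\rho\le c,
$$
and therefore $\varepsilon\lambda_m\le C_0\rho$. Since $\lambda_0=0$, this holds for every $m$. By (\ref{iota}) and (\ref{norms}),
$$
|S_kf|\le C_0\big(1+\Phi^*(X+\varepsilon s)^{1/2}\big)|f|
$$
for all $f$. By the criterion following (\ref{gram}), this is the assertion of the theorem.

\begin{cor}
\label{cor:free}
Let $X_1,\ldots,X_n$ be free and atomless, and let $Y$ be a nondegenerate tuple free from $X$. Then $X+Y$ has a dual system, bounded conjugate variables, and finite $\Phi^*$ and $\chi^*$.
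\end{cor}

Nondegeneracy is exactly the right condition on $Y$. If $Y_1$ is a scalar and the law of $X_1$ is singular, then $\Phi^*(X+Y)\geq\Phi^*(X_1)=\infty$.

All known consequences of finite Fisher information apply to the sums in Theorem \ref{thm:sum}. For instance, $W^*(X+Y)$ is a factor without property $\Gamma$ when $n\geq2$ \cite{Dab}. Every nonconstant self-adjoint polynomial in $X+Y$ has a H\"older continuous distribution function \cite{BM}.

\section{The regularization process}
\label{sect:process}

For real $t\geq1$, let $X^{\boxplus t}$ be a tuple with cumulant series $tR_X$. By Nica and Speicher \cite{NS} it exists, and is realized by $tpXp$ in $p\M p$, where $p$ is a projection of trace $1/t$ free from $X$. We determine when it is regular.

For a nilpotent tuple $a$ on $V$ and a positive definite form $H$, put
$$
\|a\|_H^2=\sup_{f\ne0}\frac{\sum_kH(a_kf)}{H(f)} .
$$

\begin{defn}
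The pair $(a,H)$ is \emph{$\ell$-admissible} for $X$ if $\Lambda_X(H)\le\ell H$. Let $\ell(X)\in[0,\infty]$ be the supremum of the $\ell\geq0$ such that $\|a\|_H$ is bounded over all $\ell$-admissible pairs in all dimensions, with $\sup\emptyset=0$. The \emph{atomicity} and the \emph{critical time} of $X$ are
$$
\theta(X)=\frac1{1+\ell(X)},\qquad t_c(X)=\frac1{1-\theta(X)}=1+\frac1{\ell(X)} .
$$
\end{defn}

The definition is modelled on one variable with law $\mu$. There the Wick series is the resolvent $(\omega-x)^{-1}$ divided by its mean, and $a$ is that mean. As $\omega$ approaches an atom $x_0$ nontangentially, $a$ becomes infinite, while the squared $L^2$-norm of the normalized resolvent tends to $1/\mu(\{x_0\})$.

The atomicity is controlled by the noise at any one scale, with a constant independent of $n$.

\begin{prop}
\label{prop:theta}
For every tuple $X$ and every $\varepsilon>0$, we have $\theta(X)\le2\,\iota_X(\varepsilon)$. In particular $\theta(X)^2\le4(n-\delta^\star(X))$.
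\end{prop}

We may assume that $\ell(X)$ is finite. Fix $\ell>\ell(X)$. We first show that $\|a\|_H$ takes every positive value on $\ell$-admissible pairs.

Start from an admissible pair $(a,H)$ with $\|a\|_H$ as large as we please. Choose a basis $f_1,f_2,\ldots$ in which all the $a_k$ are strictly upper triangular. Let $H_N$ make this basis orthogonal, with $H_N(f_i)=N^i$. As $N\to\infty$, the norm of each $a_w$ with $w\ne\emptyset$ tends to zero. So for large $N$ the pair $(a,H_N)$ is admissible and $\|a\|_{H_N}$ is as small as we please. All forms on the segment from $H$ to $H_N$ are admissible, and $\|a\|$ varies continuously along it. This proves the claim.

Put $\beta=1/(1+\ell)$, and choose an admissible pair with $y:=\varepsilon^2\|a\|_H^2=\beta/2$. By (\ref{semi}), $\Lambda_{\varepsilon s}(H)\le qH$ with $q=y/(1-y)$, and $\ell q<1$. Summing over alternating compositions in Lemma \ref{lem:split}, we find
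$$
H(J_{X+\varepsilon s}f)\le\frac{(1+\ell)(1+q)}{1-\ell q}\,H(f)=\frac{H(f)}{\beta-y}=\frac2\beta H(f).
$$
Identity (\ref{extract}) with $e=1$ holds for any tuple $X$. With (\ref{CS}) it gives
$$
\varepsilon^2\sum_kH(a_kf)\le\iota_X(\varepsilon)^2\,\frac2\beta\,H(f).
$$
Thus $\beta/2\le2\iota_X(\varepsilon)^2/\beta$, that is, $\beta\le2\iota_X(\varepsilon)$. Letting $\ell$ decrease to $\ell(X)$ proves the proposition.

\begin{thm}
\label{thm:power}
Let $X$ be any tuple, let $t_c=t_c(X)$, and let $t\geq1$.

\emph{(i)} If $t>t_c$, then $X^{\boxplus t}$ is regular.

\emph{(ii)} If $t<t_c$, then $\delta^\star(X^{\boxplus t})\le n-\frac14(1-t/t_c)^2$.

\noindent Hence, for $t\ne t_c$, each of the four conditions in (\ref{chain}) holds for $X^{\boxplus t}$ if and only if $t>t_c$. Moreover,
\begin{equation}
\label{atomlaw}
\theta(X^{\boxplus t})=\max\big(0,\ t\,\theta(X)-(t-1)\big).
\end{equation}
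If $\delta^\star(X)=n$, then $X^{\boxplus t}$ is regular for every $t>1$.
\end{thm}

Put $Z=X^{\boxplus t}$. For every nilpotent tuple $a$ we have
\begin{equation}
\label{power}
\Lambda_Z=\sum_{r\geq1}t(t-1)^{r-1}\Lambda_X^r .
\end{equation}
For integer $t$ this is Lemma \ref{lem:split}. Both sides are polynomials in $t$, since the sum is finite and each $\tau(A_u^*A_v)$ is a polynomial in the cumulants. So the identity holds for all $t\geq1$.

Suppose that $t>t_c$, so that $1/(t-1)<\ell(X)$. Let $C$ bound $\|a\|_H$ on the $\frac1{t-1}$-admissible pairs. Take $a=S$ on $V_m$, let $H$ be any positive definite form, and put
$$
H'=tH+(t-1)\Lambda_Z(H).
$$
By (\ref{power}), $\Lambda_X(H')=\Lambda_Z(H)\le H'/(t-1)$. So $(S,H')$ is admissible, and $H'(S_kf)\le C^2H'(f)$. Now let $H$ tend to $\Pi$. By (\ref{gram}), $H'$ tends to $\Pi+(t-1)G$, which lies between $(t-1)G$ and $tG$. Therefore
$$
G(S_kf)\le C^2\frac t{t-1}\,G(f),
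$$
with a constant independent of $m$. This proves (i).

Suppose next that $t<t_c$. Choose $\ell>\ell(X)$ with $(t-1)\ell<1$. By (\ref{power}), every $\ell$-admissible pair for $X$ is $\ell'$-admissible for $Z$, where $\ell'=t\ell/(1-(t-1)\ell)$. Hence $\ell(Z)\le\ell'$, which means that
$$
\theta(Z)\geq1-\frac{t\ell}{1+\ell}.
$$
Letting $\ell$ decrease to $\ell(X)$ gives $\theta(Z)\geq1-t/t_c$. Proposition \ref{prop:theta} now yields (ii).

By (i), (ii) and (\ref{chain}), $t_c(X)$ is the infimum of the $t\geq1$ for which $X^{\boxplus t}$ is regular. Since $Z^{\boxplus u}=X^{\boxplus tu}$ in law, $t_c(Z)=\max(1,t_c(X)/t)$. This is (\ref{atomlaw}). Finally, $\delta^\star(X)=n$ forces $\theta(X)=0$ by Proposition \ref{prop:theta}, and so $t_c=1$. The theorem is proved.

\smallskip

For $n=1$, the number $\theta(X)$ is the mass of the largest atom of the law $\mu$ of $X$. Indeed, for $t>1$ the measure $\mu^{\boxplus t}$ has an atom exactly when $\mu$ has one of mass greater than $1-1/t$ \cite{BB}. A law with an atom is not regular, and a law without atoms has $\delta^\star=1$. Formula (\ref{atomlaw}) thus extends the one-variable rule for atoms.

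It remains to estimate the critical time in general. It is invariant under invertible affine changes of variables, so any nondegenerate tuple can be normalized as in the next statement.

\begin{prop}
\label{prop:bounds}
\emph{(i)} If $\tau(X_j)=0$ and $\tau(X_jX_k)=\delta_{jk}$, then
$$
t_c(X)\le1+\Big\|\sum_jX_j^2\Big\| .
$$

\emph{(ii)} Let $X$ be any tuple and let $B_1,\ldots,B_n$ be square matrices of the same size. If the kernel of $1-\sum_jB_j\otimes X_j$ has normalized trace $d$, then $\theta(X)\geq d$.
\end{prop}

For (i), put $L^2=\|\sum X_j^2\|$ and $X_0=1$. Let $(a,H)$ be $\ell$-admissible with $\ell<L^{-2}$, and work in the Hilbert space $(V,H)\otimes L^2(\M)$. For $f\in V$, write
$$
F=J_X^{-1}f=\sum_{j=0}^ng_j\otimes X_j,\qquad\text{where }g_j=-a_jf\text{ for }j\geq1 .
$$
Then $\|F\|^2=\sum_{j\geq0}H(g_j)$ and $F+J_X^\circ F=f\otimes1$. Moreover,
$$
\langle F,J_X^\circ F\rangle=\sum_{j\geq0}\langle FX_j,J_X^\circ g_j\rangle .
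$$
As $J_X^\circ g_j$ is centered, we may subtract from $FX_j$ its mean $g_j\otimes1$. We have
$$
\sum_{j\geq0}\|FX_j-g_j\otimes1\|^2=\sum_{j\geq0}\|FX_j\|^2-\|F\|^2\le L^2\|F\|^2,
$$
and $\sum_{j\geq0}\|J_X^\circ g_j\|^2\le\ell\|F\|^2$. So $|\langle F,J_X^\circ F\rangle|\le L\sqrt\ell\,\|F\|^2$, and consequently $(1-L\sqrt\ell)\|F\|\le H(f)^{1/2}$. It follows that $\|a\|_H\le(1-L\sqrt\ell)^{-1}$. Hence $\ell(X)\geq L^{-2}$, which is (i).

For (ii) we use a theorem of Mai, Speicher and Yin \cite{MSY}: if $\Phi^*(Z)<\infty$, then every full square linear pencil evaluated at $Z$ has trivial kernel. This applies in particular to pencils with constant term $1$. Realize $Z=X^{\boxplus t}$ as $tpXp$. If $d>1-1/t$, the kernel of $1-\sum B_j\otimes X_j$ meets the range of $1\otimes p$ nontrivially. So $1-t^{-1}\sum B_j\otimes Z_j$ has a kernel, $\Phi^*(Z)=\infty$, and $t\le t_c$. This proves (ii).

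\smallskip

Two examples show that (i) is sharp. First, let $X$ be an orthonormal basis of the real centered functions on $n+1$ points, and let $\beta$ be the smallest weight of a point. Then $\|\sum X_j^2\|=1/\beta-1$. The indicator of a lightest point, divided by $\beta$, is a pencil as in (ii) with $d=1-\beta$. Hence $t_c=1/\beta$. So (i) is attained for every $n$ and every possible value of $\|\sum X_j^2\|$.

Second, let $X$ be an orthonormal basis of the traceless Hermitian $N\times N$ matrices, so that $n=N^2-1$ and $\sum X_j^2=N^2-1$. With matrix units $E_{ij}$, the element $N\sum E_{ij}\otimes E_{ij}$ is a pencil in $X$ with constant term $1$, and it has rank one. Thus $d=1-N^{-2}$ and $t_c=N^2$. On the other hand, no nonzero real linear combination of the $X_j$ has an atom of mass greater than $1-1/N$. All these combinations become regular for $t>N$, while the tuple itself stays singular for every $t<N^2$.

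\end{document}
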